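\documentclass[reqno,10pt]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lb}{\mathcal{L}}
\newcommand{\Core}{\mathcal{C}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Harm}{\mathcal{H}}
\newcommand{\Pull}{\mathcal{B}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Bd}{\mathrm{Bd}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\capa}{\operatorname{cap}}
\renewcommand{\Re}{\operatorname{Re}}

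\title[Length Spectra and Ruelle Resonances]
{Length Spectra and Ruelle Resonances for Open Hyperbolic 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a length spectrum is shared by at most finitely many oriented, non-elementary, convex cocompact hyperbolic 3-manifolds of infinite volume, with no hypothesis on their topology. The proof uses a classical-quantum correspondence to calculate the order of the Ruelle zeta function at zero. This order turns out not to be a topological invariant.
\end{abstract}

\maketitle

\section{Introduction}

The lengths of the closed geodesics of a closed hyperbolic surface determine that surface up to finitely many possibilities. This is McKean's theorem \cite{mckean}, and Borthwick, Judge, and Perry \cite{bjp} prove its counterpart for geometrically finite surfaces of infinite area. Each argument first extracts topological information from the lengths, through the trace formula or the Selberg zeta function, and then appeals to compactness inside a single moduli space.

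In dimension three the closed case is also understood, because the length spectrum determines both the systole and the volume \cite{fried, kelmer}. In infinite volume there is no volume to be read off, and the Selberg zeta function involves holonomy angles as well as lengths. Finiteness has been obtained for convex cocompact manifolds of a prescribed homotopy type, by Kim \cite{kim:iso} when the boundary is incompressible and by Courtois and Kim \cite{ck} when there is no handlebody factor. As far as we know, two questions have remained open: whether the length spectrum bounds the topology, and whether finiteness survives in the presence of handles, for instance for Schottky manifolds. This article answers both affirmatively.

One place where lengths alone are known to detect topology is the order of the Ruelle zeta function at zero. Fried \cite{fried} expresses this order by Betti numbers on closed hyperbolic manifolds. It is topological for negatively curved surfaces, whether closed \cite{dz, bws} or with convex boundary \cite{h:zeta}, but it changes under generic conformal perturbation of a closed hyperbolic 3-manifold with positive first Betti number \cite{cddp}. On convex cocompact manifolds of odd dimension, Lee \cite{lee} has recently studied the behaviour at zero after twisting by a representation of the isometry group not fixed by the Cartan involution. That hypothesis excludes the untwisted function, which is the one needed here.

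Our tool is the classical-quantum correspondence of Dyatlov, Faure, and Guillarmou \cite{dfg}, as developed for convex cocompact quotients by Guillarmou, Hilgert, and Weich \cite{ghw} and by Hadfield \cite{h:ruelle}. Horosphere operators reduce Ruelle resonant states to equivariant distributions carried by the limit set, and integration over the fibres of the unit tangent bundle turns these into solutions of an elliptic equation. We apply this idea to 1-forms, at a spectral parameter which lies in the exceptional set of \cite{h:ruelle}.

Throughout, $X=\Gamma\backslash\Hy$ where $\Gamma\subset G:=\mathrm{PSL}_2(\C)$ is torsion-free, convex cocompact, non-elementary, and not cocompact. We call such a manifold \emph{open}. Its \emph{length spectrum} is the set of lengths of its oriented primitive closed geodesics, counted with multiplicity and without any marking.

\begin{theorem}\label{thm:finite}
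Up to isometry, there are only finitely many open hyperbolic 3-manifolds with a given length spectrum.
\end{theorem}

Cyclic groups must be excluded since their holonomy angle may be varied freely. Finiteness cannot be improved to uniqueness because of Sunada-type examples \cite{bgp}. We do not treat cusps or higher dimensions, and the proof gives no explicit bound on the number of manifolds.

The second theorem involves a classical object and a quantum one. The classical object is the Ruelle zeta function
\[
\zeta(s):=\prod_{\gamma}\left(1-e^{-s\ell(\gamma)}\right),
\]
a product over oriented primitive closed geodesics which continues meromorphically to $\C$. For the quantum object, let $\Sigma_1,\dots,\Sigma_c$ be the components of the conformal boundary $\partial X$. Given $f\in\R^c$, let $\varphi_f$ be the harmonic function on $X$ with boundary value $f_i$ on $\Sigma_i$, and define the quadratic form
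\[
Q(f):=\pi\sum_{i=1}^c|\chi(\Sigma_i)|\,f_i^2-\int_X|d\varphi_f|^2 .
\]
Write $g$ for the sum of the genera of the $\Sigma_i$, and $b_2$ for the second Betti number of $X$.

\begin{theorem}\label{thm:order}
For every open hyperbolic 3-manifold,
\[
\ord_{s=0}\zeta=g-2b_2+\nu
\]
where $\nu$ is a non-negative integer which vanishes if and only if $Q$ is non-degenerate. In particular $\nu=0$ when $\partial X$ is connected. For each closed oriented surface $\Sigma$ of genus at least two, both $\nu=0$ and $\nu>0$ occur among quasi-Fuchsian manifolds diffeomorphic to $\Sigma\times\R$.
\end{theorem}

Here is an outline of the argument. Near zero, $\zeta$ is the quotient of the Selberg zeta function, whose divisor is known \cite{pp}, by a factor which counts covector-valued Ruelle resonant states at $\lambda=-1$. The horosphere operator sends these states to a parameter at which there are no resonances. They therefore come from currents on the limit set, and the Poisson operator identifies them with two copies of a space of square-integrable harmonic 1-forms of dimension $b_2$. This gives Theorem~\ref{thm:order}, hence
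\[
|\chi(X)|\le\ord_{s=0}\zeta+2b_2 .
\]
We then use the same harmonic forms a second time. They concentrate near the convex core and are small wherever the injectivity radius is large, from which we deduce that $b_2$ is at most $\frac14|\chi(X)|$ plus a multiple of the number of short closed geodesics. So the length spectrum bounds $|\chi(X)|$.

Two points require care. The Poisson operator has a kernel at $\lambda=-1$, and Jordan blocks there would spoil the preceding inequality. Both issues are resolved by separating currents according to their complex type. Also, a bound on $|\chi(X)|$ does not give compactness, as handles may become arbitrarily long. We show that such a degeneration leaves finitely many convex cocompact pieces, one of which carries the full critical exponent, and that this piece must be the entire manifold.

The sections are arranged as follows. Section~\ref{sec:hspace} collects facts about hyperbolic space and convex cores. Section~\ref{sec:ruelle} relates $\zeta$ to Ruelle resonant states and places these in the first band. Section~\ref{sec:quantum} treats the Selberg zeta function, and Section~\ref{sec:poisson} proves the correspondence with harmonic forms. Section~\ref{sec:betti} bounds $b_2$, and Section~\ref{sec:limits} deals with families of bounded Euler characteristic. The two theorems are assembled in Section~\ref{sec:proof}.

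\section{Hyperbolic Space}\label{sec:hspace}

\subsection{Upper half-space model}

Write $x=(z,\rho)\in\C\times\R^+$ with metric $(|dz|^2+d\rho^2)/\rho^2$, and fix a base point $o$. For $y\in\C$ set
\[
P(x,y):=\frac{\rho}{|z-y|^2+\rho^2},
\qquad
k(x,y):=\frac{z-y}{|z-y|^2+\rho^2},
\qquad
\kappa:=d_xk .
\]
The map $x\mapsto(k,P)$ is an isometry sending $y$ to $\infty$. Identities for $k$ and $P$ may therefore be checked on $z$ and $\rho$. In particular
\begin{equation}\label{eq:kappa}
d\kappa=0,
\qquad
d{*}\kappa=0,
\qquad
d\log P\wedge\kappa=\pm i\,{*}\kappa,
\end{equation}
with a sign independent of $y$.

\subsection{Horosphere operator}

Let $\pi:S\Hy\to\Hy$ be the unit tangent bundle, and let $B:S\Hy\to\Sph$ send a vector to the backward endpoint of its geodesic. Let $\E\to S\Hy$ be the bundle with fibre $\xi^\perp$ at $(x,\xi)$, with the connection obtained by projecting the Levi-Civita connection. Denote by $A$ the covariant derivative along the geodesic flow, and by $\nabla_-$ the covariant derivative along the unstable horospheres, whose tangent spaces are identified with $\E$. Thus $\nabla_-$ takes sections of $\otimes^m\E^*$ to sections of $\otimes^{m+1}\E^*$, and
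\begin{equation}\label{eq:comm}
[A,\nabla_-]=-\nabla_-,
\end{equation}
see \cite{dfg} and \cite[Section 3]{h:ruelle}.

On $B^{-1}(\C)$ we use the coordinates $(x,y)$ with $y=B(x,\xi)$. The geodesics leaving $y$ are the level curves of $k$, and the horospheres at $y$ are the level sets of $P$. Hence $\kappa$ is a section of $\E^*\otimes\C$, the section $P^{-1}\kappa$ is annihilated by both $A$ and $\nabla_-$, and
\begin{equation}\label{eq:eta}
AP=-P,\qquad\nabla_-P=0,\qquad A\eta=\eta,\qquad\nabla_-\eta=0,
\qquad\text{where }\eta:=P^{-2}\kappa .
\end{equation}

The tangent spaces of the fibres of $\pi$ are also identified with $\E$. For a 1-current $w$ on $\Sph$, that is, a 1-form with distributional coefficients, let $\Pull w$ be the restriction of $B^*w$ to these tangent spaces. The map $\Pull$ is injective and $G$-equivariant, and
\begin{equation}\label{eq:pull}
\Pull(a\,dy)=-\tfrac12\,a(y)\,\eta .
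\end{equation}
Indeed, on the vertical geodesic above $y$ one has $\Pull(dy)=-\frac12dz$ and $\eta=dz$, and both sides are invariant under the unipotent group fixing $y$. The measure on the fibre above $x$ is $4P(x,y)^2\,d^2y$. Finally, forms of types $(1,0)$ and $(0,1)$ give a $G$-invariant parallel splitting $\E^*\otimes\C=\Lb\oplus\overline\Lb$, in which $\eta$ spans $\Lb$.

\subsection{Convex cocompact quotients}

All invariant objects above descend to $SX$. Let $\Lambda$ be the limit set of $\Gamma$ and $\Omega$ its complement, so that $\overline X=\Gamma\backslash(\Hy\cup\Omega)$ is compact. We arrange that $\infty\in\Omega$. Every $\Sigma_i$ has genus at least two, and
\begin{equation}\label{eq:chi}
\chi(X)=\tfrac12\chi(\partial X)=c-g<0 .
\end{equation}

The Hausdorff dimension $\delta$ of $\Lambda$ lies in $(0,2)$, and $\sum_\gamma e^{-s\,d(o,\gamma o)}$ converges precisely for $s>\delta$ \cite{sullivan:density}. The number $n_X(T)$ of oriented primitive closed geodesics of length at most $T$ has exponential growth rate $\delta$ \cite{perry}. So the length spectrum determines $\delta$. If $\delta\le\delta_0$ with $1\le\delta_0<2$, the bottom of the $L^2$ spectrum of the Laplacian satisfies \cite{sullivan:pos}
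\begin{equation}\label{eq:lambda0}
\lambda_0(X)\ge\delta_0(2-\delta_0).
\end{equation}

\subsection{Convex core}

Let $\Core\subset X$ be the convex core and $r$ the distance to it. Then $\overline X\setminus\Core$ is a collar of $\partial X$, and $|dr|=1$ outside $\Core$ \cite{em}. There, $\sinh r$ is locally the supremum of the hyperbolic sines of the signed distances to support planes, each of which solves $\operatorname{div}\operatorname{grad}v=3v$. So $\sinh r$ is a weak subsolution of this equation. Testing against $\psi/\cosh r$ gives
\begin{equation}\label{eq:meancurv}
-\int\langle d\psi,dr\rangle\ge2\int\psi\tanh r
\end{equation}
for every Lipschitz $\psi\ge0$ with compact support in $X\setminus\Core$.

We need three further facts, in which $K$ denotes a universal constant. The boundary of $\Core$ is intrinsically hyperbolic \cite{em}, and Canary \cite{canary} bounds the volume of $\Core$:
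\begin{equation}\label{eq:core}
\area(\partial\Core)\le4\pi|\chi(X)|,
\qquad
\lambda_0(X)\vol(\Core)\le K|\chi(X)| .
\end{equation}
If $\ell_\beta$ is the length of the bending lamination, the surface $\{r=t\}$ has area $2\pi|\chi(\partial X)|\cosh^2t+\ell_\beta\sinh t\cosh t$. When $\partial X$ is incompressible, $\ell_\beta$ is at most a universal multiple of $|\chi(\partial X)|$ by Bridgeman's theorem \cite{bridgeman}, see also \cite{bbb}. Hence
\begin{equation}\label{eq:shell}
\vol\{2\le r\le3\}\le K|\chi(X)|
\qquad\text{if $\partial X$ is incompressible.}
\end{equation}

\section{Ruelle Resonances}\label{sec:ruelle}

Let $K_+\subset SX$ be the image of $B^{-1}(\Lambda)$, and let $E_+^*$ be the restriction to $K_+$ of the conormal bundle of the fibres of $B$. Define
\[
\Res^j_m(\lambda):=\left\{u\in\mathcal D'(SX;\otimes^m\E^*)\;\middle|\;
\operatorname{supp}u\subset K_+,\ \mathrm{WF}(u)\subset E_+^*,\ (A+\lambda)^ju=0\right\},
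\]
where sections are complex valued. By \cite[Theorems 1 and 2]{dg}, in the form recalled in \cite[Section 4]{h:ruelle}, these spaces stabilise as $j$ increases to a finite dimensional space $\Res_m(\lambda)$. Its elements are the generalised Ruelle resonant states.

For an oriented closed geodesic, not necessarily primitive, write $\ell$ for its length, $\ell^\sharp$ for its primitive length, and $\theta$ for its holonomy angle. Set $q:=e^{-\ell-i\theta}$. The linearised Poincar\'e map $\mathcal P$ satisfies $|\det(1-\mathcal P)|=e^{2\ell}|1-q|^4$. The trace formula \cite[Theorem 4]{dg} therefore states that
\[
F_m(\lambda):=\sum\frac{\ell^\sharp\,e^{-(\lambda+2)\ell}\,(2\cos\theta)^m}{|1-q|^4},
\]
summed over all such geodesics, continues meromorphically to $\C$ with residue $\dim\Res_m(\lambda)$ at each point $\lambda$. The series converges for $\Re\lambda>\delta-2$. Since $\delta<2$,
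\begin{equation}\label{eq:nores}
\Res_m(0)=0\qquad\text{for all }m.
\end{equation}

The Selberg zeta function $Z(s)$ is the product of $1-e^{-s\ell}q^i\bar q^{\,j}$ over $i,j\ge0$ and over oriented primitive closed geodesics. It is meromorphic on $\C$ \cite{pp}.

\begin{lemma}\label{lem:factor}
We have $\ord_{s=0}\zeta=\ord_{s=0}Z-\dim\Res_1(-1)$.
\end{lemma}

\begin{proof}
For $\Re s$ large,
\[
\frac{\zeta'}{\zeta}(s)-\frac{Z'}{Z}(s)+F_1(s-1)
=\sum\ell^\sharp e^{-s\ell}\left(1-\frac1{|1-q|^2}+\frac{2e^{-\ell}\cos\theta}{|1-q|^4}\right).
\]
As $|1-q|^{-2}=1+2e^{-\ell}\cos\theta+O(e^{-2\ell})$, the bracket is $O(e^{-2\ell})$. The right side is thus holomorphic for $\Re s>\delta-2$. Take residues at $s=0$.
\end{proof}

\subsection{Band structure}

The space $\Res_1(-1)$ is the direct sum of its $\Lb$-valued part, which we denote $W$, and the complex conjugate of $W$. Let $\Bd$ be the space of $\Gamma$-invariant currents of type $(1,0)$ on $\Sph$ with support in $\Lambda$.

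\begin{lemma}\label{lem:band}
If $u\in W$ and $(A-1)^2u=0$, then the lift of $u$ to $S\Hy$ is
\[
\left(a_1(y)+a_0(y)\log P\right)\eta
\]
for distributions $a_0,a_1$ supported in $\Lambda$, and the lift of $(1-A)u$ is $a_0(y)\,\eta$. Moreover $\Pull$ induces an isomorphism from $\Bd$ to $W\cap\ker(A-1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:comm} we have $A\nabla_-=\nabla_-(A-1)$. A differential operator enlarges neither supports nor wave-front sets, so $\nabla_-u\in\Res_2(0)$. This space is zero by \eqref{eq:nores}.

Write the lift of $u$ as $v\eta$, where $v$ is a distribution on $\Hy\times\C$ supported in $\Hy\times\Lambda$. By \eqref{eq:eta}, $\nabla_-v=0$ and $A^2v=0$. In the coordinates $(k,\log P,y)$ this says that $v$ is independent of $k$ and affine in $\log P$, which gives the two formulae.

If $(A-1)u=0$ then $a_0=0$, and by \eqref{eq:pull} the lift is $\Pull w$ for a $(1,0)$-current $w$ supported in $\Lambda$. This current is $\Gamma$-invariant because $\Pull$ is injective and equivariant. Conversely, for $w\in\Bd$, the section $\Pull w$ descends to $SX$ and is annihilated by $A-1$. As it is obtained by pull-back under the submersion $B$, it satisfies the support and wave-front conditions.
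\end{proof}

\section{Scattering Poles}\label{sec:quantum}

In this section $\rho$ is a geodesic boundary defining function. Near $\partial X$ the metric is $(d\rho^2+h_\rho)/\rho^2$ with $h_\rho=h+\rho^2h_2+O(\rho^4)$. The Gauss equation gives $\tr_hh_2=-K_h$, where $K_h$ is the curvature of $h$. The positive Laplacian therefore reads
\begin{equation}\label{eq:laplace}
\Delta=-(\rho\partial_\rho)^2+2\rho\partial_\rho+\rho^2\left(K_h\,\rho\partial_\rho+\Delta_h\right)+O(\rho^4).
\end{equation}

We recall the scattering operator from \cite{gz}. For $f\in C^\infty(\partial X)$ and $s\neq2$ close to $2$, there is a unique solution of $(\Delta-s(2-s))\varphi=0$ of the form
\[
\varphi=\rho^{2-s}F+\rho^sF',
\qquad F,F'\in C^\infty(\overline X),\quad F|_{\partial X}=f,
\]
and $S(s)f:=F'|_{\partial X}$. This family has a simple pole at $s=2$ whose residue is a non-zero multiple of $\Delta_h$. The normalised operator
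\[
T(s):=2^{2s-2}\,\frac{\Gamma(s-1)}{\Gamma(1-s)}\,(1+\Delta_h)^{\frac{1-s}2}\,S(s)\,(1+\Delta_h)^{\frac{1-s}2}
\]
is a holomorphic Fredholm family on $L^2(\partial X)$ near $s=2$. The operator $T(2)$ is self-adjoint, and its kernel consists of the locally constant functions. Set
\[
\mu:=\tr\operatorname*{Res}_{s=2}\,T(s)^{-1}T'(s).
\]
Since $T(s)T(2-s)=1$, this is the multiplicity of the scattering pole at $s=0$. As $0$ is not an $L^2$ eigenvalue of $\Delta$, the description of the divisor of $Z$ by Patterson and Perry \cite[Theorems 1.5 and 1.6]{pp} and Bunke and Olbrich \cite{bo} gives
\begin{equation}\label{eq:pp}
\ord_{s=0}Z=\mu-\chi(X).
\end{equation}

The next calculation is that of the total $Q$-curvature in \cite{gz}, applied to locally constant rather than constant functions.

\begin{lemma}\label{lem:mu}
We have $\mu\ge c$, with equality if and only if $Q$ is non-degenerate.
\end{lemma}

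\begin{proof}
Let $f$ be real and locally constant, and write $F=f+\rho^2f_2+\cdots$. By \eqref{eq:laplace}, the coefficient of $\rho^{4-s}$ in $(\Delta-s(2-s))\rho^{2-s}F$ is
\[
4(s-2)f_2+(2-s)K_hf+\Delta_hf .
\]
So $f_2=\frac14K_hf$, which has no pole at $s=2$. The recursion for the later coefficients is regular at $s=2$, and so is the resolvent of $\Delta$. Hence $S(s)f$ is holomorphic there. Calling its value $S_0f$, we obtain at $s=2$ the harmonic function
\[
\varphi_f=f+\rho^2\left(\tfrac14K_hf+S_0f\right)+O(\rho^3),
\]
which is smooth on $\overline X$. Green's formula gives
\[
\int_X|d\varphi_f|^2=-2\int_{\partial X}f\left(\tfrac14K_hf+S_0f\right),
\]
and then Gauss--Bonnet gives $\int_{\partial X}f\,S_0f=\frac12Q(f)$. Note that $S(s)$ is symmetric for real $s$.

Decompose $L^2(\partial X)$ into $\ker T(2)$, of dimension $c$, and its orthogonal complement. The integer $\mu$ is the order of vanishing of the determinant of the Schur complement of $T(s)$ on $\ker T(2)$. Both off-diagonal blocks are $O(s-2)$, and $1/\Gamma(1-s)$ has a simple zero at $s=2$. So the Schur complement is a non-zero constant times $(s-2)Q+O((s-2)^2)$. The lemma follows.
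\end{proof}

\section{Boundary Currents and the Poisson Operator}\label{sec:poisson}

Let $\Harm$ be the space of closed and coclosed 1-forms on $X$ which, near $\partial X$, equal $d\varphi$ for some $\varphi\in\rho^2C^\infty(\overline X)$. Such forms are square-integrable. They define classes in $H^1(\overline X,\partial X)$, a space of dimension $b_2$ by Lefschetz duality. A form with trivial class is the differential of a harmonic function vanishing on $\partial X$, hence is zero by the maximum principle. Thus
\begin{equation}\label{eq:harmupper}
\dim\Harm\le b_2 .
\end{equation}

Regarding $\E^*$ as a subbundle of $\pi^*T^*X$, integration over the fibres gives a map $\pi_*$ from sections of $\E^*$ to 1-forms on $X$. The composition $\pi_*\Pull$ is the Poisson operator.

The next proposition has a counterpart for closed manifolds in \cite{cddp}. The relation between invariant currents on the limit set, harmonic forms, and cohomology was proposed by Patterson and is studied by Lott \cite{lott} and, including generalised invariant currents, by Olbrich \cite{olbrich}; see also \cite{mp}. We give a direct proof of the statement we need.

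\begin{proposition}\label{prop:corr}
The operator $A-1$ vanishes on $W$, and $\pi_*:W\to\Harm$ is an isomorphism between spaces of dimension $b_2$. In particular $\dim\Res_1(-1)=2b_2$.
\end{proposition}

\begin{proof}
Take first $u_0\in W\cap\ker(A-1)$, with lift $a_0(y)\eta$, and set $\omega_0:=\pi_*u_0$. By the formula for the fibre measure, $\omega_0$ lifts to
\[
4\langle a_0,\kappa(x,\cdot)\rangle=4\,d\varphi,
\qquad
\varphi(x):=\langle a_0,k(x,\cdot)\rangle .
\]
This form is closed and coclosed by \eqref{eq:kappa}. Since $a_0$ is supported in $\Lambda$, the function $\varphi$ is smooth in $(z,\rho^2)$ near $\Omega\cap\C$. Every $\Gamma$-orbit in $\Omega$ meets $\C$, so $\omega_0$ is smooth on $\overline X$.

At $\rho=0$ we have $k=1/(\bar z-\bar y)$. The pull-back $\beta$ of $\omega_0$ to $\partial X$ is therefore of type $(0,1)$. By Stokes' theorem,
\[
\int_{\partial X}\beta\wedge\bar\beta=\int_Xd(\omega_0\wedge\bar\omega_0)=0,
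\]
which for a form of pure type forces $\beta=0$. So $\varphi$ is locally constant on $\Omega\cap\C$, and $\omega_0\in\Harm$.

Suppose $\omega_0=0$. Then $\varphi$ is constant, and it tends to zero as $\rho\to\infty$, so $\varphi=0$. Letting $\rho\to0$ shows that the convolution of $a_0$ with $1/\bar z$ vanishes. Applying $\partial_z$ gives $a_0=0$. Thus $\pi_*$ injects $W\cap\ker(A-1)$ into $\Harm$.

We next exclude Jordan blocks. Let $u\in W$ with $(A-1)^2u=0$, and apply the above to $u_0:=(1-A)u$. By Lemma~\ref{lem:band}, the form $\omega_1:=\pi_*u$ lifts to
\[
4\langle a_1,\kappa\rangle+4\langle a_0,\kappa\log P\rangle .
\]
By \eqref{eq:kappa}, $d\omega_1=\pm i\,{*}\omega_0$. With respect to a smooth metric on $\overline X$ we have $\omega_1=O(|\log\rho|)$ and $\omega_0=O(\rho)$. Hence
\[
\pm i\int_{\rho\ge\varepsilon}|\omega_0|^2
=\int_{\rho\ge\varepsilon}d(\omega_1\wedge\bar\omega_0)
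=O(\varepsilon|\log\varepsilon|).
\]
So $\omega_0=0$, whence $u_0=0$. The nilpotent operator $A-1$ on $W$ has the same kernel as its square, so it vanishes. With \eqref{eq:harmupper} and Lemma~\ref{lem:band} we now have
\[
\dim\Bd=\dim W\le\dim\Harm\le b_2 .
\]

It remains to produce $b_2$ independent elements of $\Bd$. Let $\alpha$ be a closed 1-form with compact support in $X$, and write its lift as $d\psi$. Then $\psi\circ\gamma=\psi+p(\gamma)$, with $|p(\gamma)|\le\|\alpha\|_\infty\,d(o,\gamma o)$. Near $\Omega$ the function $\psi$ is locally constant, so it has a locally constant boundary value $f$ on $\Omega$.

Let $D\subset\Omega$ be a compact set whose translates cover $\Omega$. The spherical area of $\gamma D$ is $O(e^{-2d(o,\gamma o)})$, while $f=O(1+d(o,\gamma o))$ on $\gamma D$. Since $\delta<2$, the set $\Lambda$ is null and $f\in L^1(\Sph)$. The current $\partial f$ is $\Gamma$-invariant and supported in $\Lambda$, so $\partial f\in\Bd$.

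If $\partial f=0$ then $f$ is antiholomorphic on $\Sph$, hence constant. In that case $p=0$, and $\psi-f$ descends to a compactly supported primitive of $\alpha$. Representatives of a basis of $H^1_c(X)$ therefore give independent elements of $\Bd$, and $\dim H^1_c(X)=b_2$.
\end{proof}

\section{Harmonic Forms and Short Geodesics}\label{sec:betti}

We bound $\dim\Harm$ by the method of DeGeorge and Wallach \cite{dw}, see also \cite{abb}. Because $X$ has infinite volume, we must first confine the forms to a compact set. The space $\Harm$ is closed under conjugation, so we work with real forms. Set $\Nb:=\{r\le2\}$, and write $\|\cdot\|_U$ for the $L^2$ norm on a set $U$.

\begin{lemma}\label{lem:mass}
Every $\omega\in\Harm$ satisfies $\|\omega\|_X\le3\|\omega\|_\Nb$.
\end{lemma}

\begin{proof}
On the collar $X\setminus\Core$ we have $\omega=d\varphi$, with $\varphi$ harmonic and $\varphi=O(\rho^2)$. Both $\varphi$ and $d\varphi$ are square-integrable on $U:=\{r\ge1\}$. As $X$ is complete, cut-offs at infinity contribute nothing in what follows.

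Apply \eqref{eq:meancurv} to $\psi=\sigma(r)\varphi^2$, where $\sigma$ is Lipschitz, non-decreasing, at most one, and zero for $r\le1$. The term containing $\sigma'$ is non-positive and may be dropped. Letting $\sigma$ increase to the indicator function of $(1,\infty)$ gives
\[
2\tanh(1)\,\|\varphi\|_U^2\le2\|\varphi\|_U\|\omega\|_U,
\]
so $\|\varphi\|_U\le2\|\omega\|_X$.

Now let $\sigma$ rise linearly from $0$ at $r=1$ to $1$ at $r=2$. Since $\varphi$ is harmonic,
\[
\|\omega\|^2_{X\setminus\Nb}\le\int\sigma(r)|d\varphi|^2
=-\int_{1\le r\le2}\varphi\,\langle dr,d\varphi\rangle
\le2\|\omega\|_X\|\omega\|_\Nb .
\]
Adding $\|\omega\|_\Nb^2\le\|\omega\|_X\|\omega\|_\Nb$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:point}
There is a function $\epsilon:\R^+\to\R^+$, tending to zero at infinity, such that every closed and coclosed 1-form $\omega$ on the ball $B(o,R)\subset\Hy$ satisfies $|\omega(o)|^2\le\epsilon(R)\|\omega\|^2_{B(o,R)}$.
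\end{lemma}

\begin{proof}
Write $\omega=d\varphi$ and expand $\varphi$ in spherical harmonics, using polar coordinates $(t,\vartheta)$. The components are orthogonal for the Dirichlet integral. The component of degree one is $f(t)\langle\omega(o),\vartheta\rangle$, where $f$ is the regular radial solution with $f'(0)=1$. The function $f$ has a non-zero limit at infinity, since it is proportional to the radial part of the Poisson integral of a linear function. Keeping only the angular derivatives of this component,
\[
\|\omega\|^2_{B(o,R)}\ge\frac{8\pi}3\,|\omega(o)|^2\int_0^Rf(t)^2\,dt,
\]
and the integral tends to infinity with $R$.
\end{proof}

\begin{proposition}\label{prop:betti}
Given $\ell_0>0$ and $\delta_0\in[1,2)$, there are constants $L$ and $C$ such that
\[
b_2(X)\le\tfrac14|\chi(X)|+C\,n_X(L)
\]
for every open $X$ with systole at least $\ell_0$ and with $\delta\le\delta_0$.
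\end{proposition}

\begin{proof}
Suppose first that $\partial X$ is incompressible. Consider the test function which equals $1$ on $\Nb$ and decreases linearly in $r$ to $0$ at $r=3$. With \eqref{eq:lambda0} and \eqref{eq:shell} it gives
\[
\vol(\Nb)\le\frac{K|\chi(X)|}{\delta_0(2-\delta_0)} .
\]

Let $\omega_1,\dots,\omega_{b_2}$ be an orthonormal basis of $\Harm$, whose dimension is given by Proposition~\ref{prop:corr}. Evaluation at a point $x$ has rank at most three on $\Harm$. So Lemma~\ref{lem:point} gives $\sum_i|\omega_i(x)|^2\le3\epsilon(R)$ whenever $\inj(x)\ge R$. We always have $\inj(x)\ge\ell_0/2$. By Lemma~\ref{lem:mass},
\[
b_2\le9\int_\Nb\sum_i|\omega_i|^2
\le27\,\epsilon(R)\vol(\Nb)+27\,\epsilon(\ell_0/2)\vol\{\inj<R\}.
\]
Choose $R$, depending only on $\delta_0$, so that the first term is at most $\frac14|\chi(X)|$. Set $L:=2R$.

If $\inj(x)<R$, some $\gamma\neq1$ moves a lift $\tilde x$ by less than $L$. The distance $t$ from $\tilde x$ to the axis of $\gamma$ satisfies
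\[
\cosh t\,\sinh\tfrac12\ell(\gamma)\le\sinh\tfrac12d(\tilde x,\gamma\tilde x).
\]
So $\ell(\gamma)\le L$, and $t$ is bounded in terms of $L$ and $\ell_0$. Thus $\{\inj<R\}$ is covered by $n_X(L)$ balls of bounded radius, which proves the estimate in this case.

In general, take a Grushko decomposition $\Gamma=\Gamma_1*\dots*\Gamma_m*F$, with $F$ free of rank $m'$ and each $\Gamma_i$ freely indecomposable and not cyclic. Each $\Gamma_i$ is a retract of $\Gamma$, so it is undistorted and hence convex cocompact. The manifold $X_i:=\Gamma_i\backslash\Hy$ is open, has systole at least $\ell_0$, and has exponent at most $\delta_0$. Its boundary is incompressible by the loop theorem. We have
\[
b_2(X)=\sum_ib_2(X_i),
\qquad
|\chi(X)|=\sum_i|\chi(X_i)|+m+m'-1,
\qquad
n_X(L)\ge\sum_in_{X_i}(L).
\]
The last inequality holds because distinct primitive conjugacy classes of the free factors remain distinct and primitive in $\Gamma$. Summing the estimates for the $X_i$ gives the result.
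\end{proof}

\section{Geometric Limits}\label{sec:limits}

\subsection{Marked lengths}

The first lemma is a local form of marked length rigidity, compare \cite{kim:marked}. We include a proof, which also covers groups preserving a plane. Here $\ell$ denotes translation length on $G$.

\begin{lemma}\label{lem:rigid}
Let $\Gamma\subset G$ be torsion-free, non-elementary, and convex cocompact. Let $\varrho_j:\Gamma\to G$ be homomorphisms converging pointwise to the inclusion. Suppose that, for each $\gamma$, the equality $\ell(\varrho_j\gamma)=\ell(\gamma)$ holds for all but finitely many $j$. Then, for large $j$, the map $\varrho_j$ is conjugation by an element $M_j\in G$, and $M_j\to1$.
\end{lemma}

\begin{proof}
For $\gamma\ne1$, the condition $\ell(\varrho\gamma)=\ell(\gamma)$ says that $\tr^2\varrho\gamma$ lies on the ellipse $\{2+2\cosh(\ell(\gamma)+i\theta)\mid\theta\in\R\}$. This is a real polynomial condition on the real algebraic set $\operatorname{Hom}(\Gamma,G)$. By Hilbert's basis theorem, the set $V$ on which all these conditions hold is defined by finitely many of them. So $\varrho_j\in V$ for large $j$.

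Fix $\alpha\neq1$ in $\Gamma$. We claim that $\tr^2\varrho\alpha$ takes finitely many values on $V$. Choose $\beta\in\Gamma$ not commuting with $\alpha$. For $\varrho\in V$, conjugate so that
\[
\varrho\alpha=\begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},
\qquad
\varrho\beta=\begin{pmatrix}a&b\\c&d\end{pmatrix},
\qquad
\lambda^2=e^{\ell(\alpha)+i\theta}.
\]
We have $bc\neq0$, as otherwise $\varrho[\alpha,\beta]$ would have translation length zero. We have $a\ne0$, as otherwise $\ell(\alpha^n\beta)$ would tend to zero. The trace of $\varrho(\alpha^n\beta)$ is $t_n=a\lambda^n+d\lambda^{-n}$, and its larger eigenvalue is $t_n-t_n^{-1}+O(t_n^{-3})$. Therefore
\[
\ell(\alpha^n\beta)=n\ell(\alpha)+2\log|a|+2e^{-n\ell(\alpha)}x_n,
\qquad
x_n=\Re\left(bc\,a^{-2}e^{-in\theta}\right)+o(1).
\]
It follows that $|a|$, and then the sequence $x_n$, are independent of $\varrho\in V$. If $x_n\to0$, then $\theta\in\pi\mathbb Z$. If not, the relation $x_{n+1}+x_{n-1}-2x_n\cos\theta\to0$ determines $\cos\theta$. This proves the claim.

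A real algebraic set is locally path connected. So, for large $j$, a path in $V$ joins the inclusion to $\varrho_j$. Lift the images of a finite generating set continuously to $\mathrm{SL}_2(\C)$ along this path. By the claim, the trace of every word is constant along it. An irreducible representation is determined up to conjugacy by its character \cite[Proposition 1.5.2]{cs}, which provides $M_j$. Finally, $M_j$ sends three fixed points of elements of $\Gamma$ to points converging to them, so $M_j\to1$.
\end{proof}

\subsection{Centres of ideal triangles}

Let $Y(X)\subset X$ be the image of the set of centres of ideal triangles with vertices in $\Lambda$. An ideal triangle has inradius $\frac12\log3$, which lies between $\frac12$ and $1$. Every axis of $\Gamma$ is a side of such a triangle, so every closed geodesic passes within distance $1$ of $Y(X)$.

\begin{lemma}\label{lem:centres}
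If $X$ has systole at least $\ell_0$ and $\delta\le\delta_0<2$, then $Y(X)$ is covered by at most $C|\chi(X)|$ balls of radius $1$, where $C$ depends only on $\ell_0$ and $\delta_0$.
\end{lemma}

\begin{proof}
Set $t:=\frac14\min(\ell_0,1)$. For $x\in Y(X)$ the ball $B(x,2t)$ is embedded, and $\Core$ contains a totally geodesic disc of radius $t$ centred at $x$. On one side of this disc, draw the normal segments of length $t$. Each either meets $\partial\Core$ or lies in $\Core$. Orthogonal projection to the disc does not increase area, and the normal exponential map does not decrease volume. Hence
\[
\pi t^2\le\area\left(\partial\Core\cap B(x,2t)\right)+t^{-1}\vol\left(\Core\cap B(x,2t)\right).
\]
Sum over a maximal $4t$-separated subset of $Y(X)$, and apply \eqref{eq:lambda0} and \eqref{eq:core}.
\end{proof}

\subsection{Bounded Euler characteristic}

\begin{proposition}\label{prop:limits}
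Let $X_j$ be a sequence of open hyperbolic 3-manifolds with a common length spectrum and with $|\chi(X_j)|$ bounded. Then infinitely many of the $X_j$ are isometric.
\end{proposition}

\begin{proof}
The manifolds share their systole $\ell_0$, their counting function $n(T)$, and their exponent $\delta\in(0,2)$. We pass to subsequences freely. By Lemma~\ref{lem:centres}, $Y(X_j)$ is covered by a bounded number of unit balls. Group together those which remain a bounded distance apart. We obtain $D>0$ and points $x_j^1,\dots,x_j^m\in X_j$, whose mutual distances tend to infinity, such that the balls $B(x_j^a,D)$ cover $Y(X_j)$ and every closed geodesic meets one of them.

For each $a$, write $X_j=\Gamma_j^a\backslash\Hy$ with $o$ lying above $x_j^a$. We may assume that $\Gamma_j^a$ converges in the Chabauty topology to a closed subgroup $\Gamma^a$. Every non-trivial element of $\Gamma_j^a$ moves every point by at least $\ell_0$, and the same then holds for $\Gamma^a$. So $\Gamma^a$ is discrete and torsion-free, and it is trivial, cyclic loxodromic, or non-elementary.

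In the last case we claim that $\Gamma^a$ is convex cocompact. Let $p$ be the centre of an ideal triangle with vertices in its limit set. Loxodromic fixed points are dense in that set, so $p$ is a limit of centres $p_j$ of ideal triangles with vertices in the limit sets of $\Gamma_j^a$. The image of $p_j$ lies in $Y(X_j)$, at bounded distance from $x_j^a$. For large $j$ it therefore lies in $B(x_j^a,D)$. In the limit, $d(p,\Gamma^ao)\le D$.

Now let $\xi\neq\xi'$ be limit points of $\Gamma^a$, and take further limit points $\xi_n\to\xi$. The centres of the triangles $(\xi',\xi,\xi_n)$ tend to $\xi$ within distance $1$ of the geodesic from $\xi'$ to $\xi$, and they lie within distance $D$ of $\Gamma^ao$. Thus every limit point is conical. The claim follows from \cite{bm, bowditch}.

In all three cases $\Gamma^a$ is finitely presented. Approximate its generators by elements of $\Gamma_j^a$. A sequence of elements of $\Gamma_j^a$ which tends to $1$ is eventually trivial, so the relations hold for large $j$. This gives homomorphisms $\varrho_j^a:\Gamma^a\to\Gamma_j^a$ converging to the inclusion, with two properties.
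\begin{enumerate}
\item[(i)] For each $\gamma\in\Gamma^a$ we have $\ell(\varrho_j^a\gamma)=\ell(\gamma)$ for large $j$. Indeed, all translation lengths in the groups $\Gamma_j^a$ lie in one closed discrete subset of $\R$.
\item[(ii)] For each $R$ and for large $j$, every element of $\Gamma_j^a$ which moves $o$ by at most $R$ equals $\varrho_j^a\gamma$ for some $\gamma\in\Gamma^a$ which moves $o$ by at most $R$. Indeed, a sequence $\gamma_j$ of exceptions would subconverge to such a $\gamma$, and then $\gamma_j^{-1}\varrho_j^a\gamma\to1$.
\end{enumerate}

Fix $T$. A closed geodesic of $X_j$ of length at most $T$ is represented, for some $a$, by an element of $\Gamma_j^a$ which moves $o$ by at most $T+2D$. By (i) and (ii), for large $j$ this element is $\varrho_j^a\gamma$ with $\ell(\gamma)\le T$. Conjugate elements have conjugate images, so
\[
n(T)\le\sum_{a=1}^m\#\left\{\text{conjugacy classes of $\Gamma^a$ of length at most }T\right\}.
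\]
This holds for every $T$, and the left side has exponential growth rate $\delta>0$. Consequently some $\Gamma^a$ is non-elementary with critical exponent at least $\delta$. Fix this $a$.

By (i) and Lemma~\ref{lem:rigid}, after conjugating $\Gamma_j^a$ by elements tending to $1$ we have $\Gamma^a\subset\Gamma_j^a$, with $\varrho_j^a$ the inclusion, for large $j$. Both groups then have exponent $\delta$, and the Poincar\'e series of $\Gamma^a$ diverges at $\delta$. A divergent subgroup whose limit set is strictly smaller has a strictly smaller exponent \cite[Proposition 2]{dop}. So the two groups have the same limit set.

Consider the covering $\Gamma^a\backslash\Hy\to X_j$. The full preimage of the convex core of $X_j$ is the convex core of $\Gamma^a\backslash\Hy$, a compact set independent of $j$. By (ii), the covering is injective on this set for large $j$. It therefore has degree one, and $X_j$ is isometric to $\Gamma^a\backslash\Hy$.
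\end{proof}

\section{Proofs of Theorems~\ref{thm:finite} and~\ref{thm:order}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Set $\nu:=\mu-c$. Lemma~\ref{lem:factor}, Proposition~\ref{prop:corr}, and equations \eqref{eq:pp} and \eqref{eq:chi} give
\[
\ord_{s=0}\zeta=\mu-\chi(X)-2b_2=g-2b_2+\nu .
\]
By Lemma~\ref{lem:mu}, $\nu\ge0$, with equality precisely when $Q$ is non-degenerate. If $c=1$ then $\varphi_f$ is constant and $Q$ is positive definite.

Let $X\simeq\Sigma\times\R$ be quasi-Fuchsian. Then
\[
Q(f)=\pi|\chi(\Sigma)|\,(f_1^2+f_2^2)-\capa(X)\,(f_1-f_2)^2 ,
\]
where $\capa(X)$ is the Dirichlet integral of $\varphi_{(1,0)}$. So $Q$ is degenerate precisely when $\capa(X)=\frac\pi2|\chi(\Sigma)|$. By the Dirichlet principle, $\capa(X)$ is the infimum of the Dirichlet integrals of Lipschitz functions equal to $1$ far out in one end and to $0$ far out in the other. Nearby quasi-Fuchsian manifolds are bi-Lipschitz with constant close to one \cite[Appendix B]{mcmullen}. Hence $\capa$ is continuous on quasi-Fuchsian space, which is connected.

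A Fuchsian manifold has metric $dt^2+\cosh^2t\,h$ with $h$ hyperbolic, and $\varphi_{(1,0)}=\frac12(1+\tanh t)$. This gives $\capa(X)=\pi|\chi(\Sigma)|$, so $\nu=0$.

On the other hand, consider the infinite cyclic cover $\Sigma\times\R_t$ of a closed hyperbolic 3-manifold fibring over the circle with fibre $\Sigma$. It is a strong limit of quasi-Fuchsian manifolds \cite[Chapter 3]{mcmullen}. For each integer $m$, some quasi-Fuchsian manifold therefore contains a $2$-bi-Lipschitz copy of $\Sigma\times[0,m]$ whose inclusion is a homotopy equivalence. This copy separates the two ends. The function $t/m$, extended by constants, has Dirichlet integral $O(1/m)$. So $\capa$ takes arbitrarily small values. By continuity it takes the value $\frac\pi2|\chi(\Sigma)|$, and there $\nu>0$.
\end{proof}

\begin{remark}
If $\Gamma$ preserves a plane, then $\zeta$ is the Ruelle zeta function of the quotient surface $\Sigma$. Theorem~\ref{thm:order} gives the order $-\chi(\Sigma)$ when $\Sigma$ is closed and orientable. It gives $1-\chi(\Sigma)$ when $\Sigma$ is closed and non-orientable, or has funnels. These values agree with \cite{dz}, \cite{bws}, and \cite{h:zeta} respectively.
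\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The length spectrum determines $\zeta$, the systole, the exponent $\delta$, and the function $n_X$. It thus determines admissible constants $L$ and $C$ in Proposition~\ref{prop:betti}. By \eqref{eq:chi}, Theorem~\ref{thm:order}, and that proposition,
\[
|\chi(X)|\le g\le\ord_{s=0}\zeta+2b_2\le\ord_{s=0}\zeta+\tfrac12|\chi(X)|+2C\,n_X(L).
\]
Therefore
\[
|\chi(X)|\le2\ord_{s=0}\zeta+4C\,n_X(L),
\]
and the right side depends only on the length spectrum. By Proposition~\ref{prop:limits}, there is no infinite sequence of pairwise non-isometric open manifolds with that length spectrum.
\end{proof}

\end{document}
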